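\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\aff}{aff}

\begin{document}

\title{Hilbert's third problem for the Gaussian measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polytopes of equal volume need not be scissors congruent once the dimension exceeds two. We show that the Gaussian measure behaves differently. In every dimension, two convex polytopes with algebraic vertices and with the origin in their interiors have the same Gaussian measure if and only if one can be cut into finitely many polytopes and reassembled into the other by orthogonal maps. For arbitrary algebraic polytopes the same holds after adding congruent pieces. On the way we solve the stable scissors congruence problem for every group of Euclidean motions with a fixed point. As an application, we find all algebraic relations among Gaussian integrals over algebraic polytopes. An extension to indefinite quadratic forms is included.
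\end{abstract}

\maketitle

\section{Introduction}

The simplest way to show that two polytopes have the same measure is to cut one of them into pieces and move the pieces onto the other by symmetries of the measure. Hilbert's third problem asks whether every equality of volumes can be explained in this way. Dehn \cite{Dehn} showed that it cannot: a cube and a regular tetrahedron of unit volume are not scissors congruent, although both can be given algebraic vertices.

In this paper we settle the corresponding problem for the standard Gaussian measure
\begin{equation}
\gamma(P):=(2\pi)^{-n/2}\int_P e^{-|x|^2/2}\,\de x
\end{equation}
on $\R^n$ and its symmetry group $O(n)$. Some arithmetic restriction is unavoidable, since any neighbourhood of the origin can be dilated to have a prescribed measure. We therefore consider polytopes whose vertices have algebraic coordinates. For these the answer is positive in all dimensions. Two such polytopes have the same Gaussian measure exactly when they become scissors congruent under $O(n)$ after the same pieces are added to both (Theorem \ref{thm:main}). If they are convex and have the origin in their interiors, nothing needs to be added (Corollary \ref{cor:main}). Thus the single number $\gamma(P)$ determines the volume of $P$, its Dehn invariant, and the volume of its intersection with every ball about the origin.

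The proof expands a polytope in orthoschemes with a vertex at the origin. The Gaussian measure of an orthoscheme is an iterated integral of one-dimensional Gaussians, and we show that these iterated integrals are linearly independent over $\Qb$. A cancellation theorem for $O(n)$ then removes the added pieces. The same independence statement shows that a ratio $\gamma(P)/\gamma(Q)$ is either transcendental or equal to the ratio of the volumes (Theorem \ref{thm:trans}).

We have not found the Gaussian form of Hilbert's question stated in the literature. It belongs to two general open problems, which we now describe together with the earlier work that we use.

\subsection{Scissors congruence for groups of motions}

Following Hadwiger \cite{Hadwiger}, one can ask for a complete set of invariants of scissors congruence under any group $G$ of motions. For translations the answer is known in all dimensions \cite{JT,Sah}. For the full group, volume and Dehn invariant suffice in dimensions three and four \cite{Sydler,Jessen}. The recent survey \cite{KKT} lists the problem for noncommutative groups as open.

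Theorem \ref{thm:G} solves its stable form for all groups which fix a point. The starting point is the classical decomposition of a polytope into a signed sum of orthoschemes; see \cite{BFWW,Lotz} for recent uses of such decompositions. We show that the orthoschemes with first vertex at the origin form a basis, so that their multiplicities are invariants. Our cancellation theorem adapts Zylev's exchange argument \cite{Zylev}. That argument moves small pieces to arbitrary places, which $O(n)$ cannot do, and the vertices farthest from the origin need a separate induction. We make no claim about the full group of motions.

\subsection{Gaussian integrals and exponential periods}

Kontsevich and Zagier \cite{KZ} conjectured that every identity between periods follows from additivity, change of variables and Stokes' formula. In \cite[\S4.3]{KZ} they proposed the same for exponential periods, and a motivic formulation is given in \cite{FJ}. The analogy with Hilbert's problem is developed in \cite{CV}. The numbers $(2\pi)^{n/2}\gamma(P)$ are exponential periods, and our theorem confirms the conjecture for them in a strong form: only additivity and orthogonal changes of variables are needed.

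The Gaussian measure of a right triangle is a classical function in statistics \cite{Nicholson,Owen}. Up to normalization it is also the function $e_2$ of Alexandrov, Banerjee, Manschot and Pioline \cite[\S3.1]{ABMP}, who expressed their double error function through it by integrating along rays. Generalized error functions of any order were written as iterated Gaussian integrals in \cite[Lemma 2.7]{BKMN}. The recursion in Proposition \ref{prop:basic} is of this kind.

The arithmetic input is Beukers' refinement \cite{Beukers} of the Siegel--Shidlovskii theorem. Independence statements for values of the ordinary error function belong to the classical theory \cite{Shidlovskii}; see \cite{Delaygue} for a general theorem of Lindemann--Weierstrass type. For iterated integrals of any length we verify the hypothesis of Beukers' theorem by a differential argument in the style of \cite{Chen,DDMS}.

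\subsection{Outline}

In \S\ref{sec:prelim} we state Beukers' theorem and fix the notions of scissors congruence. In \S\ref{sec:iter} we introduce the iterated Gaussian integrals and prove their independence. In \S\ref{sec:sc} we construct the orthoscheme basis and prove the main theorems. In \S\ref{sec:app} we derive transcendence results for Gaussian probabilities, and in \S\ref{sec:ext} we treat indefinite forms.

\section{Beukers' theorem and scissors congruence}\label{sec:prelim}

This section collects the one deep result that we quote and the elementary properties of cutting and pasting. We end with the planar case as an illustration.

\subsection{Beukers' theorem}

We regard $\Qb$ as a subfield of $\C$. A series $\sum_{k\geq0}\alpha_kz^k/k!$ with $\alpha_k\in\Qb$ is an \emph{$E$-function} if it satisfies a nonzero linear differential equation over $\Qb(z)$ and there is a constant $C$ such that, for every $k$, all conjugates of $\alpha_k$ have absolute value at most $C^{k+1}$ and $\alpha_0,\dots,\alpha_k$ have a common denominator at most $C^{k+1}$. The $E$-functions form a ring which contains $e^{bz}$ for $b\in\Qb$.

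\begin{theorem}[{\cite[Corollary 1.4]{Beukers}}]\label{thm:beukers}
Let $f=(f_1,\dots,f_m)^t$ be a vector of $E$-functions with $f'=Af$, where the matrix $A$ has entries in $\Qb(z)$. Suppose that $f_1,\dots,f_m$ are linearly independent over $\Qb(z)$. If $\xi\in\Qb$ is nonzero and is not a pole of $A$, then $f_1(\xi),\dots,f_m(\xi)$ are linearly independent over $\Qb$.
\end{theorem}

\subsection{Scissors congruence}

Let $V$ be a Euclidean vector space of dimension $n$, and let $B_R$ be the closed ball of radius $R$ about the origin. A \emph{convex polytope} in $V$ is the convex hull of a finite set, and is assumed to have dimension $n$. A \emph{polytope} is a nonempty finite union of convex polytopes. A polytope in $\R^n$ is \emph{algebraic} if these can be chosen with vertices in $(\Qb\cap\R)^n$.

Write $[P]$ for the indicator function of $P$. Let $\Pt(V)$ be the additive group generated by these functions, where two functions are identified if they agree outside finitely many hyperplanes. For $n=0$ this group is $\Z$. Let $\Pt^+(V)$ be the set of nonnegative elements. Cutting along all the hyperplanes involved shows that these are exactly the finite sums of indicator functions of convex polytopes.

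\begin{definition}
Let $G$ be a group of linear automorphisms of $V$. Two elements $f,g\in\Pt^+(V)$ are \emph{scissors congruent under $G$}, written $f\sim_G g$, if
\begin{equation}
f=\sum_{i=1}^m[C_i],\qquad g=\sum_{i=1}^m[\phi_iC_i]
\end{equation}
for some convex polytopes $C_i$ and some $\phi_i\in G$. They are \emph{stably scissors congruent} if $f+h\sim_G g+h$ for some $h\in\Pt^+(V)$. For $G=O(V)$ we omit the subscript.
\end{definition}

When $f=[P]$ and $g=[Q]$, the $C_i$ have disjoint interiors and so do the $\phi_iC_i$. We then recover the usual notion for the polytopes $P$ and $Q$. In the stable notion the added pieces may overlap $P$ and $Q$, and are counted with multiplicity.

Two decompositions of an element of $\Pt^+(V)$ into nonnegative summands have a common refinement. Indeed, on each cell of a suitable hyperplane arrangement this is a statement about nonnegative integers. It follows that $\sim_G$ is an equivalence relation compatible with sums. It also follows that, whenever $f_1+f_2\sim_G g_1+g_2$, there are $x_{ij}\in\Pt^+(V)$ with
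\begin{equation}\label{eq:refine}
f_i=x_{i1}+x_{i2},\qquad g_j\sim_G x_{1j}+x_{2j}\qquad(i,j=1,2).
\end{equation}

\subsection{Polygons}

Join the origin to the vertices of a polygon, and drop perpendiculars from the origin to the lines of its edges. This writes the polygon as a signed sum of right triangles, each of which is carried by $O(2)$ to a triangle with vertices $(0,0)$, $(h,0)$, $(h,k)$. The Gaussian measure of the latter is Nicholson's function
\begin{equation}\label{eq:nich}
N(h,k)=\frac{hk}{2\pi}\int_{1\geq s_1\geq s_2\geq0}e^{-(h^2s_1^2+k^2s_2^2)/2}\,\de s_1\de s_2 .
\end{equation}
For example, two polygons circumscribed about the unit circle, with the same angles in different orders, consist of the same triangles and have the same measure. Our aim is to show that all coincidences between algebraic polytopes arise from such a matching.

\section{Iterated Gaussian integrals}\label{sec:iter}

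In this section we introduce the analogues of \eqref{eq:nich} in any dimension. Proposition \ref{prop:basic} lists their basic properties, Proposition \ref{prop:indep} proves their independence as functions, and Theorem \ref{thm:values} transfers it to their values.

\subsection{Definition and basic properties}

A \emph{word} is a finite sequence $w=(a_1,\dots,a_n)$ of nonzero complex numbers, called its letters. We write $|w|=n$, and $aw$ for $(a,a_1,\dots,a_n)$. A word is \emph{algebraic} if its letters are.

\begin{definition}
For a word $w=(a_1,\dots,a_n)$ we define the entire functions
\begin{equation}\label{eq:J}
J_w(z):=\int_{1\geq s_1\geq\dots\geq s_n\geq0}e^{-z(a_1s_1^2+\dots+a_ns_n^2)}\,\de s_1\cdots\de s_n,
\qquad I_w(t):=t^nJ_w(t^2).
\end{equation}
For the empty word, both are equal to $1$.
\end{definition}

\begin{proposition}\label{prop:basic}
These functions have the following properties.
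\begin{enumerate}
\item[i)] $I_{aw}'(t)=e^{-at^2}I_w(t)$. Equivalently,
\begin{equation}\label{eq:ode}
2zJ_{aw}'(z)+(|w|+1)J_{aw}(z)=e^{-az}J_w(z).
\end{equation}
\item[ii)] $J_vJ_w=\sum_uJ_u$, where $u$ runs over the shuffles of $v$ and $w$, counted with multiplicity.
\item[iii)] If $w$ is algebraic, then $J_w$ is an $E$-function.
\end{enumerate}
\end{proposition}

\begin{proof}\noindent
\begin{enumerate}
\item[i)] For $t>0$, rescaling the variables shows that $I_w(t)$ is the integral of $\exp(-\sum a_js_j^2)$ over $t\geq s_1\geq\dots\geq s_n\geq0$. Hence $I_{aw}(t)=\int_0^te^{-as^2}I_w(s)\,\de s$.

\item[ii)] Split the product of the two domains of integration according to the order of all the variables.

\item[iii)] Expanding the exponential gives $J_w(z)=\sum_k\alpha_kz^k/k!$ with
\begin{equation}
\alpha_k=(-1)^k\sum_{k_1+\dots+k_n=k}\frac{k!}{k_1!\cdots k_n!}
\prod_{j=1}^n\frac{a_j^{k_j}}{(2k_j+1)+\dots+(2k_n+1)} .
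\end{equation}
If $M$ bounds all conjugates of the $a_j$, then $(nM)^k$ bounds those of $\alpha_k$. If $D$ is a common denominator of the $a_j$, then $D^k\operatorname{lcm}(1,\dots,2k+n)^n$ is a common denominator of $\alpha_0,\dots,\alpha_k$. It grows at most exponentially in $k$, by Chebyshev's estimate. Finally, by \eqref{eq:ode} the derivatives of $J_w$ span a space of finite dimension over $\Qb(z)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Linear independence}

\begin{proposition}\label{prop:indep}
The functions $e^{bz}J_w(z)$, where $b\in\C$ and $w$ runs over all words, are linearly independent over $\C(z)$.
\end{proposition}

\begin{proof}
The functions $e^{bt^2}$ are linearly independent over $\C(t)$, so they span a ring
\begin{equation}\label{eq:ring}
\mathcal R=\bigoplus_{b\in\C}\C(t)\,e^{bt^2}.
\end{equation}
Differentiation preserves each summand. After substituting $z=t^2$, it suffices to show that the $I_w$ are linearly independent over $\mathcal R$.

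Suppose that there is a nontrivial relation $\sum_wf_wI_w=0$ with $f_w\in\mathcal R$. Let $m$ be the greatest length of a word with $f_w\neq0$. Let $k$ be the total number of nonzero components, with respect to \eqref{eq:ring}, of the $f_w$ with $|w|=m$. Choose the relation with $m$ minimal, and then with $k$ minimal. Clearly $m\geq1$. Multiplying by a unit $r(t)e^{bt^2}$, we may assume that for some word $w_0$ of length $m$ the component of $f_{w_0}$ with $b=0$ equals $1$.

Differentiating and using Proposition \ref{prop:basic} i), we obtain
\begin{equation}\label{eq:derived}
\sum_w\Bigl(f_w'+\sum_ae^{-at^2}f_{aw}\Bigr)I_w=0 .
\end{equation}
No word longer than $m$ occurs here. For $|w|=m$ the coefficient is $f_w'$, and these coefficients have fewer than $k$ nonzero components in total. By minimality, every coefficient in \eqref{eq:derived} vanishes. In particular the $f_w$ with $|w|=m$ are constants, and $f_{w_0}=1$.

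Write $w_0=a_0v$, and let $r(t)e^{-a_0t^2}$ be the component of $f_v$ with $b=-a_0$. The same component of the coefficient of $I_v$ in \eqref{eq:derived} gives
\begin{equation}
r'(t)-2a_0t\,r(t)=-1,\qquad r\in\C(t).
\end{equation}
A pole of $r$ would give a pole of higher order on the left. So $r$ is a nonzero polynomial. Since $a_0\neq0$, the left-hand side then has positive degree, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:values}
Let $\xi$ be a nonzero algebraic number. The numbers $e^bJ_w(\xi)$, where $b\in\Qb$ and $w$ runs over all algebraic words, are linearly independent over $\Qb$.
\end{theorem}

\begin{proof}
The functions $H_{b,w}(z)=e^{bz}J_w(z)$ are $E$-functions. They satisfy $H_{b,\emptyset}'=bH_{b,\emptyset}$ and, by \eqref{eq:ode},
\begin{equation}
H_{b,aw}'=\Bigl(b-\frac{|w|+1}{2z}\Bigr)H_{b,aw}+\frac1{2z}\,H_{b-a,w}.
\end{equation}
Any finite set of pairs $(b,w)$ lies in a finite set closed under $(b,aw)\mapsto(b-a,w)$. The corresponding functions solve a linear system whose only possible finite pole is $z=0$. They are linearly independent over $\Qb(z)$ by Proposition \ref{prop:indep}. Theorem \ref{thm:beukers} shows that the numbers $e^{b\xi}J_w(\xi)$ are linearly independent, and $b\xi$ runs over $\Qb$ as $b$ does.
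\end{proof}

\begin{remark}
For the empty word, Theorem \ref{thm:values} is the Lindemann--Weierstrass theorem.
\end{remark}

\section{Scissors congruence about a fixed point}\label{sec:sc}

We now turn to geometry. We construct a basis of $\Pt(V)$ which is permuted by $O(V)$, read off complete invariants, and show that the Gaussian measure encodes all of them.

\subsection{The orthoscheme basis}

\begin{definition}
A \emph{frame} is an ordered orthogonal basis $\bv=(v_1,\dots,v_n)$ of $V$. Its \emph{orthoscheme} is the simplex
\begin{equation}\label{eq:S}
S(\bv):=\{s_1v_1+\dots+s_nv_n:\ 1\geq s_1\geq\dots\geq s_n\geq0\},
\end{equation}
with vertices $c_0=0$ and $c_j=v_1+\dots+v_j$. We call $c_n$ the \emph{apex}, and the word $(|v_1|^2,\dots,|v_n|^2)$ the \emph{type}.
\end{definition}

Points $c_1,\dots,c_n$ arise from a frame in this way if and only if
\begin{equation}\label{eq:gram}
0<|c_1|<\dots<|c_n|\qquad\text{and}\qquad\langle c_i,c_j\rangle=|c_i|^2\quad\text{for }i\leq j .
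\end{equation}
Thus $S(\bv)$ determines $\bv$, and the apex is the only point of greatest norm in $S(\bv)$. Two frames lie in the same $O(V)$-orbit exactly when they have the same type.

Let $P$ be a convex polytope. For a face $F$, let $c_F$ be the point of $\aff F$ which is orthogonal to all vectors parallel to $F$. For a facet $F'$ of $F$, put $\epsilon(F,F')=0$ if $c_F\in\aff F'$. Otherwise put $\epsilon(F,F')=1$ if $c_F$ lies on the same side of $\aff F'$ as $F$, and $\epsilon(F,F')=-1$ if it does not. For a complete flag of faces $\mathcal F=(P=F_0\supset\dots\supset F_n)$, set
\begin{equation}
\epsilon(\mathcal F):=\prod_{j=1}^n\epsilon(F_{j-1},F_j),\qquad
\bv(\mathcal F):=\bigl(c_{F_j}-c_{F_{j-1}}\bigr)_{j=1}^n .
\end{equation}

\begin{proposition}\label{prop:flag}
If $\epsilon(\mathcal F)\neq0$, then $\bv(\mathcal F)$ is a frame whose apex is a vertex of $P$. In $\Pt(V)$ we have
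\begin{equation}\label{eq:flag}
[P]=\sum_{\mathcal F:\ \epsilon(\mathcal F)\neq0}\epsilon(\mathcal F)\,[S(\bv(\mathcal F))].
\end{equation}
In particular, if $P\subset B_R$ then all these orthoschemes lie in $B_R$, and if $P$ is algebraic then all their types are algebraic.
\end{proposition}

\begin{proof}
The vector $v_j=c_{F_j}-c_{F_{j-1}}$ is parallel to $F_{j-1}$ and orthogonal to $F_j$. It is nonzero if $\epsilon(F_{j-1},F_j)\neq0$. Hence the $v_j$ form a frame. Since $c_P=0$, its apex is $c_{F_n}$, which is the vertex $F_n$.

Let $F$ be a face of positive dimension. Outside finitely many hyperplanes of $\aff F$ we have
\begin{equation}\label{eq:cone}
[F]=\sum_{F'\text{ facet of }F}\epsilon(F,F')\,[\operatorname{conv}(c_F,F')].
\end{equation}
To see this, follow a generic ray from $c_F$. If it meets $F$ in a segment of positive length, it leaves through a facet of sign $1$. Unless the segment starts at $c_F$, it enters through a facet of sign $-1$. No other facet contributes along the ray, and on the remaining generic rays both sides vanish. Applying \eqref{eq:cone} to $P$, then to its facets, and so on, gives \eqref{eq:flag}.

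The last two assertions hold because the apex has greatest norm, and because each $c_F$ is obtained from the vertices by solving linear equations.
\end{proof}

To show that the expansion is unique, we look at a polytope from one of its outermost vertices. Let $|q|=R>0$, and let $P\subset B_R$ be a convex polytope containing $q$. Then $\langle x,q\rangle<R^2$ for all other $x\in P$. So $q$ is a vertex, and central projection from $q$ maps $P\setminus\{q\}$ onto a convex polytope $P_q$ in the hyperplane $q^\perp$. If the origin is interior to $P$, it is interior to $P_q$. Let $\Pt_R(V)$ be the subgroup generated by the convex polytopes in $B_R$.

\begin{proposition}\label{prop:vertex}
Let $|q|=R>0$.
\begin{enumerate}
\item[i)] There is a homomorphism $\partial_q:\Pt_R(V)\to\Pt(q^\perp)$ such that, for convex $P\subset B_R$, we have $\partial_q[P]=[P_q]$ if $q\in P$ and $\partial_q[P]=0$ otherwise.
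\item[ii)] If $S$ is an orthoscheme with apex $q$, then $S_q$ is an orthoscheme in $q^\perp$, whose type depends only on the type of $S$. Different orthoschemes with apex $q$ give different $S_q$.
\end{enumerate}
\end{proposition}

\begin{proof}\noindent
\begin{enumerate}
\item[i)] Set $\partial_qf(y)=\lim_{s\to0^+}f(q+s(y-q))$. This is additive and takes the stated values. Changing $f$ on a hyperplane affects the limit only if the hyperplane contains both $q$ and $y$, and such $y$ lie in a proper affine subspace of $q^\perp$.

\item[ii)] Let $c_j$ be the vertices of $S$ and put $A_j=|c_j|^2=\langle c_j,q\rangle$. The vertices of $S_q$ are the origin and the points
\[
c_j'=\frac{R^2c_j-A_jq}{R^2-A_j},\qquad1\leq j\leq n-1 .
\]
For $i\leq j$, Eq.~\eqref{eq:gram} gives
\[
\langle c_i',c_j'\rangle=\frac{R^4A_i-R^2A_iA_j}{(R^2-A_i)(R^2-A_j)}=\frac{R^2A_i}{R^2-A_i}.
\]
This is positive and strictly increasing in $i$. So the $c_j'$ satisfy \eqref{eq:gram}, and their norms depend only on the type of $S$. Finally, $c_j$ is recovered as the foot of the perpendicular from the origin to the line through $q$ and $c_j'$.\qedhere
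\end{enumerate}
\end{proof}

\begin{theorem}\label{thm:basis}
The elements $[S(\bv)]$, where $\bv$ runs over all frames, form a basis of the abelian group $\Pt(V)$.
\end{theorem}

\begin{proof}
They generate by Proposition \ref{prop:flag}. We prove independence by induction on $n$, the case $n=0$ being trivial. In a nontrivial relation, choose an apex $q$ of greatest norm among the orthoschemes with nonzero coefficient. Only those with apex $q$ contain $q$. By Proposition \ref{prop:vertex}, applying $\partial_q$ gives a nontrivial relation between distinct orthoschemes in $q^\perp$, contrary to the induction hypothesis.
\end{proof}

\subsection{Complete invariants}

Let $G$ be any subgroup of $O(V)$. For a $G$-orbit $\mathcal O$ of frames and $f\in\Pt(V)$, let $m_{\mathcal O}(f)\in\Z$ be the sum of the coefficients in $f$ of the $[S(\bv)]$ with $\bv\in\mathcal O$. For a convex polytope, this is the signed number of flags with $\bv(\mathcal F)\in\mathcal O$.

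\begin{theorem}\label{thm:G}
Two elements $f,g\in\Pt^+(V)$ are stably scissors congruent under $G$ if and only if $m_{\mathcal O}(f)=m_{\mathcal O}(g)$ for all orbits $\mathcal O$. In that case $f+h\sim_Gg+h$ for a sum $h$ of orthoschemes which occur in the expansion of $f-g$.
\end{theorem}

\begin{proof}
The maps $m_{\mathcal O}$ are additive, and they are $G$-invariant because $G$ permutes the basis. This proves necessity. Conversely, if the invariants agree, the positive and negative terms of $f-g$ can be paired within each orbit. Thus $f-g=\sum_i([S_i]-[\phi_iS_i])$ with $\phi_i\in G$. For $h=\sum_i[\phi_iS_i]$ we obtain $f+h=g+\sum_i[S_i]\sim_Gg+h$.
\end{proof}

For $G=O(V)$ the orbits are labelled by the types $w$, and we write $m_w$ for the invariants. The parametrization \eqref{eq:S} has Jacobian $|v_1|\cdots|v_n|$. Hence, for every polytope $P\subset\R^n$ and every $t>0$,
\begin{equation}\label{eq:gamma}
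\gamma(tP)=\frac{t^n}{(2\pi)^{n/2}}\sum_{w=(a_1,\dots,a_n)}m_w(P)\,\sqrt{a_1\cdots a_n}\;J_w(t^2/2).
\end{equation}
The sum is finite. If $P$ is algebraic, then only algebraic words occur, as one sees by cutting $P$ into algebraic convex polytopes.

\begin{theorem}\label{thm:main}
For polytopes $P,Q\subset\R^n$, the following are equivalent:
\begin{enumerate}
\item[i)] $P$ and $Q$ are stably scissors congruent under $O(n)$;
\item[ii)] $\vol(P\cap B_R)=\vol(Q\cap B_R)$ for all $R>0$;
\item[iii)] $\gamma(tP)=\gamma(tQ)$ for all $t>0$.
\end{enumerate}
If $P$ and $Q$ are algebraic, these conditions are also equivalent to
\begin{enumerate}
\item[iv)] $\gamma(P)=\gamma(Q)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Integration over $B_R$ is additive and $O(n)$-invariant, so i) implies ii). Condition ii) says that every continuous function of $|x|$ has the same integral over $P$ and $Q$. This gives iii), and iii) gives iv).

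If iii) holds, then \eqref{eq:gamma} and Proposition \ref{prop:indep} show that $m_w(P)=m_w(Q)$ for all $w$. If $P$ and $Q$ are algebraic and iv) holds, then \eqref{eq:gamma} with $t=1$ gives
\[
\sum_w\bigl(m_w(P)-m_w(Q)\bigr)\sqrt{a_1\cdots a_n}\;J_w(1/2)=0 .
\]
The words and the coefficients are algebraic, so Theorem \ref{thm:values} again yields $m_w(P)=m_w(Q)$. In both cases i) follows from Theorem \ref{thm:G}.
\end{proof}

\subsection{Cancellation}

It remains to remove the added pieces. We first show that a polytope can be moved piecewise into another one if it is much smaller on every sphere about the origin.

Let $n\geq2$, and let $\sigma$ be the uniform probability measure on the unit sphere of $V$. A hyperplane meets every sphere in a null set, so for $f\in\Pt^+(V)$ and $s>0$ we may define
\begin{equation}
\nu_f(s):=\sigma\{\theta:\ f(s\theta)\geq1\}.
\end{equation}

\begin{proposition}\label{prop:pack}
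Let $n\geq2$, $0<R'<R''$ and $\delta>0$. Let $h,k\in\Pt^+(V)$, where $h\leq1$ and $h$ vanishes outside $B_{R'}$. Suppose that
\begin{equation}
\nu_h(s)\leq4^{-n}\delta,\qquad\nu_k(s)\geq\delta\qquad\text{for }0<s\leq R''.
\end{equation}
Then $k\sim h+k'$ for some $k'\in\Pt^+(V)$.
\end{proposition}

\begin{proof}
Let $\eta>0$ be small, and let $\Theta$ be a maximal set of unit vectors with mutual angles at least $\eta$. For $\theta\in\Theta$ and integers $\ell\geq0$, the cells
\[
D(\theta,\ell)=\bigl\{x:\ \langle x,\theta\rangle\geq\langle x,\theta'\rangle\text{ for all }\theta'\in\Theta,\quad
\ell\eta\leq\langle x,\theta\rangle\leq(\ell+1)\eta\bigr\}
\]
are convex polytopes which tile $V$. Call a cell \emph{occupied} if the restriction of $h$ to it is nonzero in $\Pt(V)$. This forces $\ell\eta\leq R'$. For any unit vector $\omega$, put
\[
T_\alpha(\omega,\ell)=\{s\omega':\ |\omega'|=1,\ \angle(\omega',\omega)\leq\alpha,\ \ell\eta\leq s\leq(\ell+2)\eta\}.
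\]
By maximality of $\Theta$, the nonzero points of $D(\theta,\ell)$ make an angle at most $\eta$ with $\theta$. We take $\eta$ so small that $(R'+\eta)(1/\cos\eta-1)\leq\eta$ and $R'+\eta\leq R''$. Then every occupied cell $D(\theta,\ell)$ lies in $T_\eta(\theta,\ell)$.

Let $Z$ be a finite union of hyperplanes outside which $h$ and $k$ are locally constant. Call $\omega$ \emph{$\ell$-bad} if $T_{2\eta}(\omega,\ell)\setminus\{0\}$ meets $Z$. Otherwise $h$ and $k$ are constant on this connected set. Consider a hyperplane $\langle x,u\rangle=b$ of $Z$, with $|u|=1$ and $b\geq0$. If it makes $\omega$ an $\ell$-bad vector, then $\langle\omega,u\rangle$ lies in an interval independent of $\omega$, of length $4\eta$ if $b=0$ and of length at most $4\eta+2\eta/b$ if $b>0$. The distribution of $\langle\omega,u\rangle$ has no atoms. Hence the $\ell$-bad vectors have measure at most $\varepsilon(\eta)$, where $\varepsilon(\eta)\to0$ as $\eta\to0$, uniformly in $\ell$.

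Next we count the occupied cells. Let $\beta(\alpha)$ be the measure of a cap of angular radius $\alpha$. Suppose that $D(\theta,\ell)$ is occupied and that $\angle(\omega,\theta)<\eta/2$. Then $D(\theta,\ell)\subset T_{2\eta}(\omega,\ell)$, so either $\omega$ is $\ell$-bad or $h((\ell+1)\eta\,\omega)=1$. The open caps of radius $\eta/2$ about the points of $\Theta$ are disjoint. The number $M_\ell$ of occupied cells with index $\ell$ therefore satisfies
\begin{equation}\label{eq:count}
M_\ell\,\beta(\eta/2)\leq4^{-n}\delta+\varepsilon(\eta).
\end{equation}
Moreover $\beta(2\eta)\leq4^{n-1}\beta(\eta/2)$, because $\beta(\alpha)$ is proportional to $\int_0^\alpha\sin^{n-2}t\,\de t$ and $\sin4t\leq4\sin t$.

We now go through the occupied cells $D(\theta,\ell)$ one at a time, and choose for each a unit vector $\theta^*$ such that
\begin{itemize}
\item $k((\ell+1)\eta\,\theta^*)\geq1$;
\item $\theta^*$ is not $\ell$-bad;
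\item $\theta^*$ makes an angle greater than $2\eta$ with all vectors already chosen for cells of index $\ell-1$, $\ell$ or $\ell+1$.
\end{itemize}
The first condition holds on a set of measure at least $\delta$. By \eqref{eq:count}, the other two exclude a set of measure at most
\[
\varepsilon(\eta)+3\cdot4^{n-1}\bigl(4^{-n}\delta+\varepsilon(\eta)\bigr),
\]
which is less than $\delta$ for small $\eta$. So the choice is always possible.

Move the part of $h$ in $D(\theta,\ell)$ by an orthogonal map taking $\theta$ to $\theta^*$. Its image lies in $T_\eta(\theta^*,\ell)$. These sets have disjoint interiors, on which $k\geq1$. Since $h\leq1$, the images add up to an element $h'\sim h$ with $h'\leq k$, and we take $k'=k-h'$.
\end{proof}

\begin{theorem}\label{thm:cancel}
Let $f$ and $g$ be finite sums of indicator functions of convex polytopes, each with the origin in its interior. If $m_w(f)=m_w(g)$ for all types $w$, then $f\sim g$.
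\end{theorem}

\begin{proof}
We use induction on $n$. For $n=1$, cutting at the origin writes $f$ and $g$ as sums of orthoschemes, and the hypothesis matches these by length. Let $n\geq2$, and suppose that $f$ and $g$ are not both zero. Let $R$ be the greatest norm of a point in any of the given polytopes. By symmetry we may assume that it is attained in a polytope $P^\circ$ of $f$.

We first match the outermost vertices. Fix $q_0$ with $|q_0|=R$, and for every $q$ of norm $R$ choose $\phi_q\in O(V)$ with $\phi_qq=q_0$. Define
\[
\partial:=\sum_{|q|=R}\phi_q\circ\partial_q:\ \Pt_R(V)\longrightarrow\Pt(q_0^\perp).
\]
On each element only finitely many terms are nonzero. By Proposition \ref{prop:flag}, the expansions of $f$ and $g$ involve only orthoschemes in $B_R$. By Proposition \ref{prop:vertex}, $\partial$ kills those whose apex has norm less than $R$. It sends each of the others to an orthoscheme whose type is determined by the original type. Hence $\partial f$ and $\partial g$ have the same invariants. They are again sums of convex polytopes with the origin in their interiors, so by induction they are scissors congruent under $O(q_0^\perp)$.

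Let $s>0$ be small. From each given polytope $P$, and at each vertex $q$ of norm $R$, cut off the tip
\[
P\cap\{x:\ \langle x,q\rangle\geq(1-s)R^2\}=q+[0,s]\,(P_q-q).
\]
For small $s$ this equality holds, and the tips of each $P$ are disjoint. Write $f=f_0+f_1$ and $g=g_0+g_1$, where $f_0$ and $g_0$ are the sums of the tips. The map $K:[C]\mapsto\bigl[q_0+[0,s](C-q_0)\bigr]$ is additive on $\Pt(q_0^\perp)$ and commutes with $O(q_0^\perp)\subset O(V)$. Therefore
\[
f_0\sim K(\partial f)\sim K(\partial g)\sim g_0 .
\]
It follows that $f_1$ and $g_1$ have the same invariants. They are sums of truncated convex polytopes, which lie in $B_{R'}$ for some $R'<R$. Theorem \ref{thm:G} and Proposition \ref{prop:flag} give $f_1+h\sim g_1+h$ with $h$ vanishing outside $B_{R'}$. Adding the tips, we obtain
\begin{equation}\label{eq:stable}
f+h\sim g+h .
\end{equation}

We now cancel $h$. Fix $R''$ with $R'<R''<R$, and put $2\delta=\nu_{[P^\circ]}(R'')>0$. Since $P^\circ$ is convex and contains the origin, $\nu_f\geq2\delta$ on $(0,R'']$. Write $h=h_1+\dots+h_m$, where each $h_j$ is the indicator function of a convex polytope in a cone which meets the unit sphere in measure at most $4^{-n}\delta$. By \eqref{eq:stable} and descending induction on $j$, it suffices to prove that
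\[
F+h_j\sim F'+h_j\quad\text{implies}\quad F\sim F'
\]
for all $F,F'\in\Pt^+(V)$ with $F\geq f$.

By \eqref{eq:refine} there are $x_{11},x_{12},x_{21},x_{22}\in\Pt^+(V)$ with
\[
F=x_{11}+x_{12},\quad h_j=x_{21}+x_{22},\quad F'\sim x_{11}+x_{21},\quad h_j\sim x_{12}+x_{22}.
\]
The mean of a function over a sphere about the origin is invariant under $\sim$. The last relation thus gives $\nu_{x_{12}}\leq4^{-n}\delta$, and so $\nu_{x_{11}}\geq\delta$ on $(0,R'']$. Also $x_{22}\leq h_j$. Proposition \ref{prop:pack} now gives $x_{11}\sim x_{22}+k'$ for some $k'\in\Pt^+(V)$. Consequently
\[
F\sim k'+x_{22}+x_{12}\sim k'+h_j=k'+x_{22}+x_{21}\sim x_{11}+x_{21}\sim F'.\qedhere
\]
\end{proof}

Combining Theorems \ref{thm:G}, \ref{thm:main} and \ref{thm:cancel}, we arrive at the answer to Hilbert's question.

\begin{corollary}\label{cor:main}
Let $P,Q\subset\R^n$ be algebraic convex polytopes with the origin in their interiors. Then $\gamma(P)=\gamma(Q)$ if and only if $P$ and $Q$ are scissors congruent under $O(n)$.
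\end{corollary}

\begin{remark}
We comment on the hypotheses.
\begin{itemize}
\item Algebraicity is needed. There is a real $t>1$ with $\gamma([-\frac12,t])=\gamma([-1,1])$, and these intervals violate condition ii) of Theorem \ref{thm:main}.
\item Reflections are needed. The mirror image of a frame is not in its $SO(n)$-orbit. By Theorem \ref{thm:G}, an orthoscheme and its mirror image are therefore not stably scissors congruent under $SO(n)$.
\item Convexity and the position of the origin enter only in Theorem \ref{thm:cancel}. Without them we prove stable scissors congruence, and we do not know whether the added pieces can always be removed.
\end{itemize}
\end{remark}

\section{Application: Transcendence of Gaussian probabilities}\label{sec:app}

In this section we determine the algebraic relations among the integrals
\[
\mathcal G(P):=\int_Pe^{-|x|^2/2}\,\de x=(2\pi)^{n/2}\gamma(P),
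\]
where $P$ runs over the algebraic polytopes of all dimensions $n\geq1$. An algebraic affine change of variables reduces any nondegenerate normal law with algebraic mean and covariance to the standard one, so such laws are covered as well.

\subsection{A transcendence basis}

Order the positive real algebraic numbers by size. A nonempty word in these letters is a \emph{Lyndon word} if it is lexicographically smaller than all its proper nonempty suffixes. Let $\mathcal S$ be the $\Qb$-vector space with the words in these letters as a basis, equipped with the shuffle product. By Radford's theorem \cite{Radford}, $\mathcal S$ is the polynomial algebra on the Lyndon words.

\begin{theorem}\label{thm:ring}
The $\Qb$-algebra generated by the numbers $\mathcal G(P)$ is isomorphic to $\mathcal S$. It is the polynomial algebra freely generated by the numbers $J_w(1/2)$, where $w$ runs over the Lyndon words.
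\end{theorem}

\begin{proof}
The linear map $\mathcal S\to\C$, $w\mapsto J_w(1/2)$, is multiplicative by Proposition \ref{prop:basic} ii) and injective by Theorem \ref{thm:values}. Its image contains every $\mathcal G(P)$ by \eqref{eq:gamma}. Conversely, for $w=(a_1,\dots,a_n)$ the number $J_w(1/2)$ is an algebraic multiple of $\mathcal G(S(\bv))$, where $v_j=\sqrt{a_j}\,e_j$.
\end{proof}

For example, let $\Phi$ be the standard normal distribution function. The numbers $\sqrt{2\pi}\,(\Phi(h)-\frac12)$ for algebraic $h>0$, together with the numbers $2\pi N(h,k)$ for algebraic $0<h<k$, are algebraically independent. The remaining values of \eqref{eq:nich} are then given by
\[
N(h,k)+N(k,h)=\bigl(\Phi(h)-\tfrac12\bigr)\bigl(\Phi(k)-\tfrac12\bigr),
\]
which comes from cutting a rectangle along its diagonal.

\subsection{Probabilities}

Write $R(P)=\max_{x\in P}|x|$.

\begin{theorem}\label{thm:trans}
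Let $P,Q\subset\R^n$ be algebraic polytopes.
\begin{enumerate}
\item[i)] If $\gamma(P)/\gamma(Q)$ is algebraic, then it is rational and equal to $\vol(P)/\vol(Q)$, and moreover $R(P)=R(Q)$.
\item[ii)] If $0<t_1<\dots<t_m$ are algebraic, then $\mathcal G(t_1P),\dots,\mathcal G(t_mP)$ are algebraically independent. In particular, at most one of the numbers $\gamma(t_iP)$ is algebraic.
\item[iii)] There is a real number $\kappa$, independent of $n$ and $P$, such that $\gamma(P)$ is transcendental whenever $R(P)^2\neq\kappa n$.
\end{enumerate}
\end{theorem}

\begin{proof}\noindent
\begin{enumerate}
\item[i)] Call the ratio $\lambda$. By \eqref{eq:gamma} and Theorem \ref{thm:values}, $m_w(P)=\lambda m_w(Q)$ for all $w$. Not all $m_w(Q)$ vanish, so $\lambda=b/a$ with positive integers $a,b$. By Theorem \ref{thm:G}, $a[P]$ and $b[Q]$ are stably scissors congruent. Hence $\vol(P\cap B_R)=\lambda\vol(Q\cap B_R)$ for all $R$, which gives both claims.

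\item[ii)] Let $X_i\in\mathcal S$ correspond to $\mathcal G(t_iP)$, and let $a$ be the largest letter in the words with $m_w(P)\neq0$. Dilation by $t_i$ multiplies all letters by $t_i^2$. So the letter $t_i^2a$ occurs in $X_i$ but not in $X_1,\dots,X_{i-1}$. Grade the integral domain $\mathcal S$ by the number of occurrences of this letter. Then $X_i$ has a nonzero component of positive degree, so it is transcendental over the subalgebra of degree zero. That subalgebra contains $X_1,\dots,X_{i-1}$.

\item[iii)] Suppose that $P\subset\R^n$ and $P'\subset\R^{n'}$ are algebraic polytopes with algebraic Gaussian measure. The Cartesian powers $P^{n'}$ and $(P')^n$ lie in $\R^{nn'}$ and also have algebraic measure. By i), $n'R(P)^2=nR(P')^2$. So $R(P)^2/n$ takes at most one value on such polytopes.\qedhere
\end{enumerate}
\end{proof}

\begin{remark}
Part i) shows, for instance, that for every $n\geq2$ the probability that a standard Gaussian vector satisfies $\sum|x_i|\leq1$, given that $\max|x_i|\leq1$, is transcendental. The possible exception in iii) comes from the factor $(2\pi)^{-n/2}$, about which Theorem \ref{thm:values} says nothing. We cannot exclude it.
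\end{remark}

\section{Extension to indefinite forms}\label{sec:ext}

The letters in \S\ref{sec:iter} were arbitrary nonzero numbers, so the stable result is not tied to positive definite forms. Let
\[
\mathsf q(x)=x_1^2+\dots+x_{n_+}^2-x_{n_++1}^2-\dots-x_n^2,\qquad n=n_++n_- .
\]
Call a convex polytope \emph{nondegenerate} if, for each face $F$, the form $\mathsf q$ is nondegenerate on the space of vectors parallel to $F$.

\begin{theorem}
Let $P,Q\subset\R^n$ be nondegenerate algebraic convex polytopes, and let $\xi$ be a nonzero algebraic number. Then
\begin{equation}\label{eq:indef}
\int_Pe^{-\xi\mathsf q(x)}\,\de x=\int_Qe^{-\xi\mathsf q(x)}\,\de x
\end{equation}
if and only if $P$ and $Q$ are stably scissors congruent under $O(n_+,n_-)$.
\end{theorem}

\begin{proof}
The integral is additive and $O(n_+,n_-)$-invariant, which gives one direction. For the other, define the points $c_F$ using orthogonality with respect to $\mathsf q$. By nondegeneracy they exist, are unique and are algebraic. The proof of \eqref{eq:cone} uses only that $c_F\in\aff F$, so \eqref{eq:flag} remains valid.

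For a flag with $\epsilon(\mathcal F)\neq0$, the vector $v_j$ spans the $\mathsf q$-orthogonal complement of the directions of $F_j$ among the directions of $F_{j-1}$. This line is nondegenerate. Hence the $v_j$ are mutually orthogonal, and the numbers $a_j=\mathsf q(v_j)$ are nonzero and algebraic. The integral over the simplex \eqref{eq:S} equals $\sqrt{|a_1\cdots a_n|}\,J_w(\xi)$, where $w=(a_1,\dots,a_n)$.

By Theorem \ref{thm:values}, Eq.~\eqref{eq:indef} forces $P$ and $Q$ to have the same signed number of flags with each word $w$. Two bases with the same word have the same Gram matrix, so they differ by an element of $O(n_+,n_-)$. Pairing the simplices as in the proof of Theorem \ref{thm:G} gives the stable scissors congruence.
\end{proof}

\begin{remark}
Purely imaginary $\xi$ are allowed, so the theorem covers Fresnel integrals over polytopes. If a face is degenerate, the point $c_F$ need not exist, and we do not treat that case.
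\end{remark}

\begin{thebibliography}{99}

\bibitem{ABMP} S.~Alexandrov, S.~Banerjee, J.~Manschot and B.~Pioline, \emph{Indefinite theta series and generalized error functions}, Selecta Math. \textbf{24} (2018); arXiv:1606.05495.

\bibitem{BFWW} T.~Baumbach, A.~Freyer, J.~Weigert and M.~Winter, \emph{The canonical form, scissors congruence and adjoint degrees of polytopes}, arXiv:2508.04275.

\bibitem{Beukers} F.~Beukers, \emph{A refined version of the Siegel--Shidlovskii theorem}, Ann. of Math. \textbf{163} (2006), 369--379.

\bibitem{BKMN} K.~Bringmann, J.~Kaszian, A.~Milas and C.~Nazaroglu, \emph{Higher depth false modular forms}, arXiv:2109.00394.

\bibitem{Chen} K.-T.~Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. \textbf{83} (1977), 831--879.

\bibitem{CV} J.~Cresson and J.~Viu-Sos, \emph{On the equality of periods of Kontsevich--Zagier}, J. Th\'eor. Nombres Bordeaux \textbf{34} (2022).

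\bibitem{Dehn} M.~Dehn, \emph{Ueber den Rauminhalt}, Math. Ann. \textbf{55} (1901), 465--478.

\bibitem{Delaygue} \'E.~Delaygue, \emph{A Lindemann--Weierstrass theorem for $E$-functions}, arXiv:2210.12046.

\bibitem{DDMS} M.~Deneufch\^atel, G.~H.~E.~Duchamp, V.~Hoang Ngoc Minh and A.~I.~Solomon, \emph{Independence of hyperlogarithms over function fields via algebraic combinatorics}, Lecture Notes in Comput. Sci. \textbf{6742}, Springer, 2011.

\bibitem{FJ} J.~Fres\'an and P.~Jossen, \emph{Exponential motives}, book manuscript.

\bibitem{Hadwiger} H.~Hadwiger, \emph{Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie}, Springer, 1957.

\bibitem{Jessen} B.~Jessen, \emph{Zur Algebra der Polytope}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1972), 47--53.

\bibitem{JT} B.~Jessen and A.~Thorup, \emph{The algebra of polytopes in affine spaces}, Math. Scand. \textbf{43} (1978), 211--240.

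\bibitem{KKT} A.~Khovanskii, V.~Kiritchenko and V.~Timorin, \emph{Valuations on polyhedra and topological arrangements}, arXiv:2601.03176.

\bibitem{KZ} M.~Kontsevich and D.~Zagier, \emph{Periods}, in: Mathematics Unlimited -- 2001 and Beyond, Springer, 2001, 771--808.

\bibitem{Lotz} M.~Lotz, \emph{Hadwiger's classification theorem on the sphere via signed orthoscheme decompositions}, arXiv:2609.17437.

\bibitem{Nicholson} C.~Nicholson, \emph{The probability integral for two variables}, Biometrika \textbf{33} (1943), 59--72.

\bibitem{Owen} D.~B.~Owen, \emph{Tables for computing bivariate normal probabilities}, Ann. Math. Statist. \textbf{27} (1956), 1075--1090.

\bibitem{Radford} D.~E.~Radford, \emph{A natural ring basis for the shuffle algebra and an application to group schemes}, J. Algebra \textbf{58} (1979), 432--454.

\bibitem{Sah} C.-H.~Sah, \emph{Hilbert's third problem: scissors congruence}, Pitman, 1979.

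\bibitem{Shidlovskii} A.~B.~Shidlovskii, \emph{Transcendental numbers}, de Gruyter, 1989.

\bibitem{Sydler} J.-P.~Sydler, \emph{Conditions n\'ecessaires et suffisantes pour l'\'equivalence des poly\`edres de l'espace euclidien \`a trois dimensions}, Comment. Math. Helv. \textbf{40} (1965), 43--80.

\bibitem{Zylev} V.~B.~Zylev, \emph{Equicomposability of equicomplementable polyhedra}, Dokl. Akad. Nauk SSSR \textbf{161} (1965), 515--516.

\end{thebibliography}

\end{document}
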